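\documentclass[11pt]{amsart}
\usepackage{amssymb}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{example}[theorem]{Example}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\def\p{\partial}
\def\R{\mathbb R}
\def\C{\mathbb C}
\def\Pr{\mathbb P}
\def\la{\langle}
\def\ra{\rangle}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\artanh}{artanh}

\begin{document}

\title{A note on Sa\u{g}lam's near log-convexity conjecture}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove a sharp Li-Yau-Hamilton type inequality in the time variable for
every symmetric positivity preserving contraction semigroup. It confirms a
conjecture of Sa\u{g}lam on continuous time Markov chains. We then improve it
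to a Harnack inequality in complex time via a monotonicity formula, and close
the gap left by Norris, Peres and Zhai in their estimate on hitting times of
random walks.
\end{abstract}

\maketitle

\section{Introduction}

In \cite{S}, Sa\u{g}lam studied how far the heat carried from one nonnegative
vector to another can be from a log-convex function of time. More precisely,
let $S$ be a symmetric substochastic matrix and let $f,g$ be nonnegative unit
vectors. He showed that $\la S^kf,g\ra^{1/k}$ is nondecreasing along each
parity class, which answered questions of Blakley-Dixon and
Erd\H{o}s-Simonovits. He also proved a weak form of log-convexity for
$\la S^kf,g\ra$, and deduced from it optimal lower bounds in communication
complexity. For the continuous time quantity $m(t)=\la e^{t(S-I)}f,g\ra$ he
conjectured the inequality
\begin{equation}\label{conj}
t^2(\log m)''(t)\ge 2\log m(t),
\end{equation}
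which he called {\it near log-convexity}. If $f=g$, then $m$ is log-convex by
the spectral theorem. If $f\ne g$ the spectral measure has no sign, and
(\ref{conj}) has to come from the positivity of the entries. As far as we know
the conjecture has remained open.

Our first aim is to prove (\ref{conj}), in a stronger form and in a general
setting. Let $e^{tL}$ be a strongly continuous semigroup of self-adjoint,
positivity preserving contractions on $L^2$ of a $\sigma$-finite measure
space. Let $f,g\ge0$ be unit vectors in $L^2$ and define
$$
m(z)=\la e^{zL}f,g\ra\quad(\re z>0),\qquad \ell(t)=-\log m(t)\quad (t>0).
$$
The function $m$ is holomorphic and $|m|\le1$. We assume throughout that
$m\not\equiv0$.

\begin{theorem}\label{T1}
The function $m$ is positive on $(0,\infty)$, and $t\ell(t)$ is a concave
function of $t^2$. Moreover
\begin{equation}\label{LYH}
t^2\ell''+t\ell'\le\ell\qquad\text{and}\qquad |t\ell'|\le\ell .
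\end{equation}
In particular (\ref{conj}) holds. The constant $2$ in (\ref{conj}) is optimal.
\end{theorem}

The method is the one used by Ni \cite{N} for the inequalities of Li-Yau
\cite{LY} and Perelman. There one pairs the evolution equation of a Harnack
quantity with a solution of the conjugate heat equation. Green's identity
expresses the deficit of the inequality as a weighted integral of squares, and
an entropy identity reduces the derivative terms to a term of order zero. In
\cite{N} the squares come from Bochner's formula, and their sign requires a
curvature condition or the Ricci flow. We differentiate only in time. Since
$\p_t$ commutes with $L$, no curvature appears, and $L$ need not even be local.

It turns out that (\ref{LYH}) is the infinitesimal form of a Harnack
inequality on the right half plane.

\begin{theorem}\label{T2}
For $t>0$ and $\re z>0$,
\begin{equation}\label{Har}
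|m(z)|\le m(t)^{\min\{\re(z/t),\ \re(t/z)\}}.
\end{equation}
In particular $|m(te^{i\theta})|\le m(t)^{\cos\theta}$ for $|\theta|<\pi/2$.
\end{theorem}

The usual passage from real to complex time is by the Phragm\'en-Lindel\"of
principle (see for example \cite{CS}), and it needs a bound on the whole
positive axis. In (\ref{Har}) a single value of $m$ suffices.

We apply these results to a problem of Norris, Peres and Zhai \cite{NPZ}. For
the simple random walk on a graph with $n$ vertices, they proved that the
first visit to a given vertex occurs at time $t$ with probability at most
$4e\log n/t$. Their examples reach the order $\sqrt{\log n}/t$, and they left
the gap open. The answer depends on the range of $t$.

\begin{theorem}\label{T3}
Consider a Markov chain on a finite set, reversible with respect to a positive
probability measure $\mu$. Let $\tau$ be the hitting time of a set $Y$, let
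$x\notin Y$, and put $N=\max\{1,\log(1/\mu(x))\}$. There is a universal
constant $C$ such that

(i) $\Pr_x(\tau=t)\le C\sqrt N/t$ for $t\ge4N$;

(ii) $\Pr_x(\tau=t)\le CN/(t\log(1+N))$ for $t\ge1$.
\end{theorem}

On a connected simple graph with $n\ge3$ vertices one has $N\le2\log n$. So
$t\,\Pr_x(\tau=t)$ is $O(\sqrt{\log n})$ for $t\ge8\log n$, and is
$O(\log n/\log\log n)$ for all $t$. We show that both orders are attained.

Some earlier work is close to ours. The entropy of the path conditioned at
both ends is the main tool of \cite{S}. For diffusions, the concavity in
Theorem \ref{T1} can be anticipated from the Benamou-Brenier formula for the
Schr\"odinger problem, which writes the cost as an infimum of affine functions
of $t^2$ (cf. \cite{GLR, CT}). That scaling is not available for the jump
processes in (\ref{conj}). Li-Yau inequalities on Dirichlet spaces, with
applications to Lie groups of polynomial growth, are the subject of the recent
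preprint \cite{D}, and we claim no novelty for first order estimates in that
setting.

Theorem \ref{T1} is proved in Section 3, using the identities collected in
Section 2. The monotonicity formula behind Theorem \ref{T2} is derived in
Section 4. Section 5 treats hitting times.

\section{Reductions and identities needed}

We first reduce everything to matrices. Call $(L,f,g)$ {\it elementary} if $L$
is a finite, symmetric, negative semidefinite matrix with $L_{xy}>0$ for
$x\ne y$, and $f,g$ are unit vectors with positive entries.

\begin{lemma}\label{Lred}
The function $m$ is a locally uniform limit, on $\re z>0$, of functions $m_j$
associated with elementary triples.
\end{lemma}

\begin{proof}
All these functions are holomorphic and bounded by $1$. By Vitali's theorem it
suffices to approximate $m$ at finitely many positive times.

Let $P=e^{\epsilon L}$. By the spectral theorem
$e^{t(P-I)/\epsilon}\to e^{tL}$ strongly as $\epsilon\to0$. Fix $\epsilon$,
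and let $\Pi$ be the orthogonal projection onto the span of the indicators of
finitely many disjoint sets of finite positive measure. These projections form
a net converging strongly to $I$. Hence
$$
\la e^{t(\Pi P\Pi-I)/\epsilon}\,\Pi f,\Pi g\ra\to
\la e^{t(P-I)/\epsilon}f,g\ra .
$$
In the basis of normalized indicators, $\Pi P\Pi$ is a symmetric matrix of
norm at most $1$ with nonnegative entries. The vectors $\Pi f,\Pi g$ are
nonnegative and their norms tend to $1$. Finally, add to the generator a small
multiple of the generator of the walk on the complete graph, perturb the two
vectors to positive ones, and normalize them.
\end{proof}

In the rest of this section $(L,f,g)$ is elementary and $t>0$ is fixed. For
$0\le s\le t$ let
$$
u=e^{sL}f,\qquad h=e^{(t-s)L}g .
$$
Both are positive, $u$ solves the heat equation, and $h$ solves the conjugate
equation $\p_sh=-Lh$. We write $m=m(t)$ and $q=m'(t)/m(t)=-\ell'(t)$. Note
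that $\la L^ku,h\ra=m^{(k)}(t)$ for every $s$. Define
$$
\rho_s(x)=\frac{u(x)h(x)}{m},\qquad
J_{xy}=\frac{L_{xy}u(x)h(y)}{m}\quad(x\ne y),
$$
so that $\rho_s$ is a probability vector. For any function $\phi$,
\begin{equation}\label{Leib}
L(u\phi)(y)=\phi(y)Lu(y)-\sum_{x}L_{xy}u(x)\left(\phi(y)-\phi(x)\right).
\end{equation}
Green's identity $\frac{d}{ds}\la F,h\ra=\la(\p_s-L)F,h\ra$, applied to
$F=u\phi$, therefore reads
\begin{equation}\label{Green}
\frac{d}{ds}\sum_x\rho_s\phi=\sum_x\rho_s\,\p_s\phi
+\sum_{x\ne y}J_{xy}\left(\phi(y)-\phi(x)\right).
\end{equation}

The first consequence is an entropy identity. Let
$\mathcal D(\rho|\nu)=\sum\rho\log(\rho/\nu)\ge0$ denote the relative entropy
of two probability vectors, and let $\sum_{\{x,y\}}$ denote the sum over
unordered pairs of distinct points.

\begin{lemma}\label{Lent}
With $\mathcal B=\frac12\mathcal D(\rho_0|f^2)+\frac12\mathcal D(\rho_t|g^2)$,
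\begin{equation}\label{ent}
\ell-t\ell'=\mathcal B+\frac12\int_0^t\sum_{\{x,y\}}
(J_{xy}-J_{yx})\log\frac{J_{xy}}{J_{yx}}\,ds .
\end{equation}
\end{lemma}

\begin{proof}
Take $\phi=\log(u/h)$ in (\ref{Green}). Then
$\sum\rho_s\p_s\phi=(\la Lu,h\ra+\la u,Lh\ra)/m=2q$. By the symmetry of $L$,
$\phi(y)-\phi(x)=-\log(J_{xy}/J_{yx})$. Hence
$$
\frac{d}{ds}\sum\rho_s\phi
=2q-\sum_{\{x,y\}}(J_{xy}-J_{yx})\log\frac{J_{xy}}{J_{yx}} .
$$
At $s=0$ we have $\phi=\ell-\log(\rho_0/f^2)$, and at $s=t$ we have
$\phi=\log(\rho_t/g^2)-\ell$. So the integral of the left side over $[0,t]$
is $2\mathcal B-2\ell$, which gives (\ref{ent}).
\end{proof}

The next lemma takes the place of Bochner's formula. Put
$$
\psi=\p_s\log u-q,\qquad W(s)=\sum_x\rho_s\psi^2,\qquad
\delta_{xy}=\psi(y)-\psi(x).
$$

\begin{lemma}\label{Lpre}
For every $s\in[0,t]$,
\begin{equation}\label{pre}
W'(s)=-\sum_{x\ne y}J_{xy}\delta_{xy}^2,\qquad
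W(s)=-\ell''(t)+\sum_{x\ne y}J_{xy}\delta_{xy}.
\end{equation}
\end{lemma}

\begin{proof}
The function $u\psi=(L-q)u$ solves the heat equation. So (\ref{Leib}) gives
$u(y)\p_s\psi(y)=-\sum_xL_{xy}u(x)\delta_{xy}$. By (\ref{Green}) with
$\phi=\psi^2$,
$$
W'=\sum_{x\ne y}J_{xy}\left(-2\psi(y)\delta_{xy}+\psi(y)^2-\psi(x)^2\right)
=-\sum_{x\ne y}J_{xy}\delta_{xy}^2 .
$$
For the second identity, note that
$$
-\ell''(t)=\frac{m''-2qm'+q^2m}{m}=\frac1m\la(L-q)(u\psi),h\ra .
$$
By (\ref{Leib}),
$(L-q)(u\psi)(y)=u(y)\psi(y)^2-\sum_xL_{xy}u(x)\delta_{xy}$. Pairing this
with $h/m$ completes the proof.
\end{proof}

\section{Synthesis}

We now combine the two lemmas, using the weight $s^2$ as in Section 4 of
\cite{N}. The result is an exact formula for the deficit in (\ref{LYH}). Let
$$
\kappa_{xy}=\frac{J_{xy}-J_{yx}}{J_{xy}+J_{yx}}\in(-1,1).
$$

\begin{proposition}\label{Pdef}
For an elementary triple,
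\begin{align}\label{deficit}
\ell-t\ell'-t^2\ell''&=\mathcal B+t^2W(t)
+\int_0^t\sum_{\{x,y\}}(J_{xy}+J_{yx})(s\delta_{xy}-\kappa_{xy})^2\,ds\\
&\quad+\int_0^t\sum_{\{x,y\}}(J_{xy}+J_{yx})\,
\kappa_{xy}(\artanh\kappa_{xy}-\kappa_{xy})\,ds .\nonumber
\end{align}
Each of the four terms on the right is nonnegative.
\end{proposition}

\begin{proof}
By (\ref{pre}),
$$
\frac{d}{ds}\left(s^2W\right)=-2s\,\ell''(t)
-\sum_{x\ne y}J_{xy}\left(s^2\delta_{xy}^2-2s\delta_{xy}\right).
$$
Since $\delta_{yx}=-\delta_{xy}$, the terms $(x,y)$ and $(y,x)$ of the last
sum add up to
$(J_{xy}+J_{yx})\left[(s\delta_{xy}-\kappa_{xy})^2-\kappa_{xy}^2\right]$.
Integrating over $[0,t]$ we obtain
$$
-t^2\ell''=t^2W(t)+\int_0^t\sum_{\{x,y\}}(J_{xy}+J_{yx})
\left[(s\delta_{xy}-\kappa_{xy})^2-\kappa_{xy}^2\right]ds .
$$
Now add (\ref{ent}), observing that
$$
\frac12(J_{xy}-J_{yx})\log\frac{J_{xy}}{J_{yx}}
=(J_{xy}+J_{yx})\,\kappa_{xy}\artanh\kappa_{xy}.
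$$
This gives (\ref{deficit}). The last term is nonnegative because
$\kappa\artanh\kappa\ge\kappa^2$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{T1}]
Define $\Lambda$ by $\Lambda(t^2)=t\ell(t)$. Then
\begin{equation}\label{Lam}
\Lambda'(t^2)=\frac{\ell+t\ell'}{2t},\qquad
\Lambda''(t^2)=\frac{t^2\ell''+t\ell'-\ell}{4t^3}.
\end{equation}
Suppose first that the triple is elementary. By Proposition \ref{Pdef},
$\Lambda$ is concave. A nonnegative concave function on $(0,\infty)$ satisfies
$0\le r\Lambda'(r)\le\Lambda(r)$, and by (\ref{Lam}) this says that
$|t\ell'|\le\ell$. Integration gives
\begin{equation}\label{real}
\ell(t)\le\max\{t/t_0,\ t_0/t\}\,\ell(t_0)\qquad(t,t_0>0).
\end{equation}

In general take $m_j\to m$ as in Lemma \ref{Lred}, and $t_0$ with $m(t_0)>0$.
Applying (\ref{real}) to $m_j$ shows that $m(t)>0$ for all $t>0$. So
$\ell_j\to\ell$ together with all derivatives, and (\ref{LYH}), (\ref{real})
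and the concavity pass to the limit. By (\ref{LYH}),
$t^2\ell''\le\ell-t\ell'\le2\ell$, which is (\ref{conj}).

For the optimality let $H$ be the heat kernel of $\R$, and let $f,g$ be the
normalized multiples of $H(0,\cdot,a/2)$ and $H(d,\cdot,a/2)$. Then
\begin{equation}\label{Gauss}
m(z)=(1+z/a)^{-1/2}\exp\left(-\frac{d^2}{4(z+a)}\right).
\end{equation}
If we let $d\to\infty$ and then $a\to0$, we find that $t^2\ell''/\ell\to2$. In
this example the matrices $\Pi P\Pi$ of Lemma \ref{Lred} are substochastic
when $\Pi$ is built from intervals of equal length. Since (\ref{conj}) is
invariant under rescaling of time, the constant is also optimal in the class
considered in \cite{S}.
\end{proof}

On a manifold, Theorem \ref{T1} gives pointwise estimates of the type proved
by Hamilton \cite{H} under curvature bounds, here for the time derivatives and
with no such bounds.

\begin{corollary}\label{Cker}
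Let $H$ be the minimal heat kernel of any connected Riemannian manifold,
complete or not. Let $A=\sqrt{H(x,x,t/2)H(y,y,t/2)}$. Then at $(x,y,t)$,
$$
|\p_t\log H|\le\frac2t\log\frac AH,\qquad
\p_t^2\log H\ge-\frac8{t^2}\log\frac AH .
$$
\end{corollary}

\begin{proof}
Let $f,g$ be the normalized multiples of $H(x,\cdot,t/4)$ and
$H(y,\cdot,t/4)$. Then $m(s)=H(x,y,s+t/2)/A$. Apply Theorem \ref{T1} at
$s=t/2$.
\end{proof}

\begin{remark}
By concavity, $t\ell(t)$ decreases to a limit $b\ge0$ as $t\to0$, and
$0\le r\Lambda'(r)\le\Lambda(r)-b$. Hence $t^2\ell'(t)\to-b$. For indicators
of two sets in a local Dirichlet space, Hino and Ram\'{\i}rez \cite{HR}
identified $4b$ as the squared distance between the sets. So the convergence
in their form of Varadhan's formula is monotone, and the formula may be
differentiated in time.
\end{remark}

\begin{remark}
The comparison of $\kappa^2$ with $\kappa\artanh\kappa$, namely of the squared
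current with the entropy production, is borrowed from the proof of the
thermodynamic uncertainty relation \cite{GHPE}.
\end{remark}

\section{Improving the inequality via a monotonicity formula}

The first inequality of (\ref{LYH}) says that
$\log|m(te^{i\theta})|\le\cos\theta\,\log m(t)$ up to second order at
$\theta=0$. To prove this for all angles we compare the heat flow with the
flow along the ray of angle $\theta$. Fix $0<|\theta|<\pi/2$ and let
\begin{equation}\label{pdef}
p=\frac{2}{1-\cos\theta}>2,\qquad \Phi(\zeta)=|\zeta|^{p-2}\zeta .
\end{equation}
The following lemma is due to Liskevich and Perelmuter \cite{LP}, who used it
to find the sector of analyticity of a symmetric Markov semigroup on $L^p$. We
include the short proof.

\begin{lemma}\label{LLP}
For $a,b\in\C$,
$\ \re\left[e^{i\theta}(b-a)\overline{(\Phi(b)-\Phi(a))}\right]\ge0$.
\end{lemma}

\begin{proof}
Let $\eta=b-a$ and $\zeta=a+r\eta$ for $0\le r\le1$. Where $\zeta\neq0$,
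$$
\eta\,\overline{\frac{d}{dr}\Phi(\zeta)}
=|\zeta|^{p-2}|\eta|^2\left(\frac p2+\frac{p-2}2\,\omega\right)
$$
for some $\omega$ with $|\omega|=1$. After multiplication by $e^{i\theta}$,
the real part of the last factor is at least
$\frac p2\cos\theta-\frac{p-2}2=0$. Now integrate in $r$.
\end{proof}

\begin{proposition}\label{Pmon}
For an elementary triple let $u=e^{sL}f$, $w=\exp(se^{i\theta}L)f$ and
$v=w/u$. Then
\begin{multline}\label{mono}
\frac{d}{ds}\sum_xu^2|v|^p
=-p\sum_{\{x,y\}}L_{xy}u(x)u(y)\\
\times\re\left[e^{i\theta}(v(y)-v(x))
\overline{(\Phi(v(y))-\Phi(v(x)))}\right]\le0 .
\end{multline}
\end{proposition}

\begin{proof}
By (\ref{Leib}),
$$
u(x)\,\p_sv(x)=(e^{i\theta}-1)v(x)Lu(x)
+e^{i\theta}\sum_yL_{xy}u(y)\left(v(y)-v(x)\right).
$$
Since $\p_s|v|^p=p\re\big(\overline{\Phi(v)}\,\p_sv\big)$, the left side of
(\ref{mono}) equals
\begin{multline*}
\left(2+p(\cos\theta-1)\right)\sum_x|v|^pu\,Lu\\
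+p\re\Big[e^{i\theta}\sum_{x,y}L_{xy}u(x)u(y)\,
\overline{\Phi(v(x))}\left(v(y)-v(x)\right)\Big].
\end{multline*}
The first term, which has no sign, vanishes by the choice (\ref{pdef}) of $p$.
Symmetrizing the second term gives the identity in (\ref{mono}), and Lemma
\ref{LLP} gives the sign.
\end{proof}

\begin{proof}[Proof of Theorem \ref{T2}]
By Lemma \ref{Lred} we may assume that the triple is elementary. At $s=0$ we
have $v=1$, so (\ref{mono}) shows that $\sum u^2|v|^p\le\sum f^2=1$ at $s=t$.
Since $\cos\theta+2/p=1$,
$$
g|w|=(gu)^{\cos\theta}\,(g^2)^{1/p}\,(u^2|v|^p)^{1/p}.
$$
H\"older's inequality at $s=t$ then gives
$$
|m(te^{i\theta})|\le\sum g|w|\le m(t)^{\cos\theta}.
$$
Also $|m|\le1$ on the imaginary axis. Hence the functions
$$
m(z)e^{\ell(t)z/t}\ \text{ on }\{|z|<t,\ \re z>0\},\qquad
m(z)e^{\ell(t)t/z}\ \text{ on }\{|z|>t,\ \re z>0\}
$$
are bounded and holomorphic, with modulus at most $1$ at every finite boundary
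point. By the maximum principle both are bounded by $1$. This is (\ref{Har}).
\end{proof}

Both exponents in (\ref{Har}) are sharp. Equality holds for $|z|\le t$ when
$f=g$ is an eigenvector. For $|z|\ge t$ the exponent is attained in the limit
by (\ref{Gauss}).

\section{Estimates on hitting times}

Let $K$ be the transition matrix of the chain in Theorem \ref{T3}, $V$ its
state space, and $U=V\setminus Y$. The restriction $Q$ of $K$ to $U$ is a
self-adjoint contraction of $L^2(U,\mu)$ with nonnegative entries, and
$Q^k1(x)=\Pr_x(\tau>k)$. Inner products and norms are those of $L^2(U,\mu)$.

The idea for part (i) is that, by Theorem \ref{T1}, the density of the hitting
time in continuous time cannot have a narrow peak. Theorem \ref{T2} transfers
this to discrete time by Cauchy's formula, a device known as analytic
depoissonization \cite{JS}.

\begin{proof}[Proof of Theorem \ref{T3}, (i)]
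Let $t\ge4N$, $k=\lfloor t/2\rfloor\ge N$, and $j=t-1-k\ge k-1$. Put
$b=Q^j(I-Q^2)1\ge0$. By the spectral theorem,
$$
\|b\|\le\max_{|\lambda|\le1}|\lambda|^j(1-\lambda^2)\le\frac2{j+2}\le\frac2k .
$$
Let $c_i=Q^ib(x)=\Pr_x(i+j<\tau\le i+j+2)$. Then $\Pr_x(\tau=t)\le c_k$, and
we may assume that $c_k>0$. Define
$$
F(z)=\sum_{i\equiv k\ (\mathrm{mod}\ 2)}c_i\frac{z^i}{i!},\qquad
G(z)=e^{-z}F(z).
$$
The events defining the $c_i$ in this sum are disjoint. Therefore
\begin{equation}\label{mass}
\int_0^\infty G(r)\,dr\le1 .
\end{equation}
On $U\times\mathbb Z_2$, with the measure $\mu$ on each sheet, let $\tilde Q$
act by $Q$ and exchange the two sheets. Take $L=\tilde Q-I$. Let $f$ be the
normalized copy of $b$ on the sheet $0$, and let $g$ be the normalized
indicator of the point $(x,k\bmod2)$. Then $G=Am$, where
$$
A=\|b\|\,\mu(x)^{-1/2}\le 2e^{N/2}/k .
$$

We claim that
\begin{equation}\label{peak}
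G(k)\le B:=2e^4\sqrt N/k .
\end{equation}
We may assume that $G(k)\ge1/k$. Then $\ell(k)\le N/2+\log2\le2N$. By
(\ref{real}) and (\ref{conj}), on $[k/2,2k]$ we have $\ell\le4N$ and
$\ell''\le32N/k^2$. So for $|r-k|\le k/(2\sqrt N)$,
$$
\ell(r)\le\ell(k)+\ell'(k)(r-k)+4 .
$$
On one side of $k$ the linear term is nonpositive. Thus $G\ge e^{-4}G(k)$ on
an interval of length $k/(2\sqrt N)$, and (\ref{peak}) follows from
(\ref{mass}).

Now $A/B\le e^{N/2}\le e^{k/2}$. By Theorem \ref{T2} and (\ref{peak}), for
$|\theta|<\pi/2$,
$$
|F(ke^{i\theta})|\le e^{k\cos\theta}B^{\cos\theta}A^{1-\cos\theta}
\le Be^k\,e^{-k(1-\cos\theta)/2}.
$$
Since $|F(-z)|=|F(z)|$, the formulae of Cauchy and Stirling give
$$
c_k\le\frac{k!\,e^k}{\pi k^k}\,B\int_{-\pi/2}^{\pi/2}
e^{-k(1-\cos\theta)/2}\,d\theta\le C'B\le\frac{C\sqrt N}{t}.\qedhere
$$
\end{proof}

For short times we return to the pairing with the conjugate solution, now in
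discrete time.

\begin{proof}[Proof of Theorem \ref{T3}, (ii)]
Let $u_s=Q^s(1_x/\mu(x))$ and $h_s=Q^s1$, both extended by zero to $Y$. Fix
$t\ge0$ and let $a=\Pr_x(t<\tau\le t+2)$. For each $0\le s\le t$,
$$
a=\la u_s,h_{t-s}\ra-\la u_{s+1},h_{t-s+1}\ra .
$$
For $z\in U$ and $w\in V$ put
\begin{gather*}
\omega=\mu(z)K(z,w)(1+u_{s+1}(z)),\qquad
\xi=\frac{1+u_s(w)}{1+u_{s+1}(z)},\\
\eta=h_{t-s}(w)-h_{t-s+1}(z)\in[-1,1].
\end{gather*}
On $U$ we have $Ku_s=u_{s+1}$ and $Kh_{t-s}=h_{t-s+1}$. Since $\mu$ is
stationary,
$$
a=\sum_{z,w}\omega(\xi-1)\eta+\sum_{z\in Y}\mu(z)K(u_sh_{t-s})(z).
$$
By reversibility the last sum is at most $\Pr_x(\tau=s+1)$. Summing over $s$,
\begin{equation}\label{sum}
(t+1)a\le1+\sum_{s,z,w}\omega(\xi-1)\eta .
\end{equation}

Let $\Theta(u)=(1+u)\log(1+u)$, which is nonnegative for $u\ge0$ and vanishes
at $0$. Using the symmetry of $Q$ and $Q1\le1$, we get
\begin{align*}
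\sum_{z,w}\omega\eta^2&=\la1+u_{s+1},\,Q(h_{t-s}^2)-h_{t-s+1}^2\ra\\
&\le\la1+u_{s+2},h_{t-s}^2\ra-\la1+u_{s+1},h_{t-s+1}^2\ra,\\
\sum_{z,w}\omega(\xi\log\xi-\xi+1)&=\la Q\Theta(u_s)-\Theta(u_{s+1}),1\ra\\
&\le\la\Theta(u_s),1\ra-\la\Theta(u_{s+1}),1\ra .
\end{align*}
Both right sides telescope in $s$. The first sum is at most
$\la1+u_{t+2},1\ra\le2$. The second is at most
$\la\Theta(u_0),1\ra=(1+\mu(x))\log(1+1/\mu(x))\le4N$. By Young's inequality,
for $\gamma>0$ and $|\eta|\le1$,
$$
\gamma(\xi-1)\eta\le(\xi\log\xi-\xi+1)+(e^{\gamma\eta}-1-\gamma\eta)
\le(\xi\log\xi-\xi+1)+e^\gamma\eta^2 .
$$
With $\gamma=\log(1+N)$, (\ref{sum}) becomes
$$
(t+1)\,\Pr_x(\tau=t+1)\le(t+1)a\le1+\frac{6N+2}{\log(1+N)}.\qedhere
$$
\end{proof}

Both estimates are attained on simple graphs. An example of the first order
was already given in \cite{NPZ}; we include one for completeness.

\begin{example}
Take the binary tree of depth $D$ with root $x$, and identify all its leaves
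to one vertex $y$. Replace each edge by a path of length $\lambda$, where
$4\le\lambda\le2^D$. The graph is simple and $2^D\le n\le\lambda2^{D+1}$.
Observed at successive distinct vertices of the tree, the depth of the walk
increases with probability $2/3$ and is reflected at $0$. The number $M$ of
such moves needed to reach $y$ satisfies $M\ge D$, and its mean and variance
are $O(D)$. The durations of the moves are independent of each other and of
$M$, with mean $\lambda^2$ and variance at most $\lambda^4$. So the hitting
time $\tau$ of $y$ has mean at least $\lambda^2D$ and standard deviation
$O(\lambda^2\sqrt D)$. By Chebyshev's inequality, for large $D$ there is a
time $t\ge(1-o(1))\lambda^2D\ge8\log n$ with
$$
\Pr_x(\tau=t)\ge\frac{c}{\lambda^2\sqrt D}\ge\frac{c'\sqrt{\log n}}{t}.
$$
\end{example}

\begin{example}
Take the $D$-ary tree of depth $D$ with root $x$, and join every leaf to a new
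vertex $y$. Then $\log n$ is comparable to $D\log D$. At $t=D+1$,
$$
\Pr_x(\tau=t)=\frac12\left(\frac{D}{D+1}\right)^{D-1}\ge\frac1{2e}
\ge\frac{c\log n}{t\log\log n}.
$$
In particular, the bound $C\sqrt{\log n}/t$ cannot hold for all $t$.
\end{example}

\begin{remark}
Theorem \ref{T3} and the examples determine the order of the supremum of
$t\,\Pr_x(\tau=t)$, both over all $t$ and over $t\ge8\log n$. They do not
determine it for each individual $t$ between $\log n/\log\log n$ and $\log n$.
That would seem to require a sharp discrete time version of (\ref{deficit}),
which we have not obtained.
\end{remark}

\end{document}
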